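# The hinge loss is essentially optimal: tight NP-hardness of 0/1-loss minimization with a margin

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose a halfspace classifies all but an $\eta$ fraction of a data set in the unit ball with margin $\gamma$. Minimizing the hinge loss then gives error $O(\eta/\gamma)$. We prove that at $\eta=\gamma^{1-\varepsilon}$ it is already NP-hard to find a halfspace that is noticeably better than guessing. The best polynomial-time approximation ratio is therefore $(1/\gamma)^{1-o(1)}$. Previously, no fixed power of $1/\gamma$ was known to be NP-hard. For the 0/1-loss support vector machine, we deduce that value $O(\mathrm{OPT}^{3/2})$ is achievable and that the exponent $3/2$ is optimal unless P = NP.

## 1. Introduction

A *data set* is a list $(a_i,y_i)_{i\le m}$ of rational points in the Euclidean unit ball of $\mathbb R^d$, with labels $y_i=\pm1$. The *error* of a classifier is the fraction of the list that it misclassifies. The optimal $\gamma$-margin error is
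$$\eta_\gamma=\min_{\|w\|_2\le1}\frac1m\#\{i:y_i\langle w,a_i\rangle\le\gamma\}.$$

Zhou, Pan, Xiu and Qi [ZPXQ] propose to minimize the 0/1 loss directly, in place of a convex surrogate. Their main example is
$$\Phi(w,w_0)=\|w\|_2^2+\vartheta w_0^2+\lambda\,\#\{i:y_i(\langle w,a_i\rangle+w_0)<1\},\tag{1}$$
where $\vartheta\ge0$ is fixed and $\lambda>0$ is part of the input. They prove local quadratic convergence of a Newton method and leave globalization open. Later methods converge globally, but to stationary points [ZXQ]. The question behind this line of work is whether an efficient algorithm for the 0/1 loss can guarantee a better classifier than the surrogate does.

The surrogate's guarantee is simple. The hinge loss $\frac1m\sum_i(1-y_i\langle w,a_i\rangle/\gamma)_+$ bounds the error of $w$ from above. Its minimum over the unit ball is at most $(1+1/\gamma)\eta_\gamma$. So convex programming achieves the ratio $O(1/\gamma)$.

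### 1.1 Previous results

**Algorithms.** The ratio $1/\gamma$ has been improved only by logarithmic factors [LS, BS]. Nearly matching lower bounds are known for particular methods, namely convex surrogates [BLSS] and kernel and generalized linear methods [DLS]. Without a margin, ratio $O(d)$ is achievable [KL].

**Hardness with a margin.** The best previous bound is due to Diakonikolas, Kane and Manurangsi [DKM, Theorem 3.3]. If NP ≠ RP, no polynomial-time learner that outputs a halfspace achieves ratio $(1/\gamma)^{1/\mathrm{polyloglog}(1/\gamma)}$. Assuming also the Sliding Scale Conjecture, they exclude $(1/\gamma)^c$ for some $c>0$. They ask whether ratio $\sqrt{1/\gamma}$ is achievable.

**Hardness without a margin.** Every constant ratio is NP-hard [ABSS]. So is distinguishing error $\delta$ from error $1/2-\delta$ [GR, FGKP].

In 2026, after OpenAI's polynomial-factor hardness result for closest vector, Song [So] proved $N^{1-\varepsilon}$ hardness for binary nearest codeword. Hair and Sahai [HS] then proved $N^{1-\varepsilon}$ hardness for the minimum distance of length-$N$ codes over every field. By the standard passage from equations to inequalities [ABSS], their theorem gives a $d^{1-\varepsilon}$ gap for the unregularized 0/1 loss. We do not claim that ratio as new. However, a gap in Hamming weight does not control the sizes of the nonzero entries. Used as a black box, it gives only exponentially small margins.

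### 1.2 New results

**Theorem 1.** For every $\varepsilon\in(0,1)$ there are $c>0$ and a deterministic polynomial-time algorithm with the following property. It maps a 3-CNF formula $\varphi$ of length $n$ to a data set in $\mathbb R^d$ and a rational $\gamma$, with $n\le d\le1/\gamma\le\mathrm{poly}(n)$, such that:

* If $\varphi$ is satisfiable, then $\eta_\gamma\le\gamma^{1-\varepsilon}$.
* Otherwise every affine halfspace has error at least $\frac12-\gamma^c$. So does every Boolean function of at most $\gamma^{-c}$ affine halfspaces.

**Corollary 2.** Fix $\varepsilon\in(0,1)$. Unless NP = RP, no learner that outputs a halfspace achieves error $(1/\gamma)^{1-\varepsilon}\eta_\gamma+\delta$ in time $\mathrm{poly}(d,1/\gamma,1/\delta)$.

This answers the question of [DKM] negatively, with the optimal exponent and without the Sliding Scale Conjecture.

**Corollary 3.** Let $\Phi^*$ be the minimum of (1). If $(w,w_0)$ solves the ordinary hinge-loss SVM with the same $\lambda$ and $\vartheta$, then
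$$\Phi(2w,2w_0)\le16(1+\Phi^*)^{3/2}.$$
Unless P = NP, for no fixed $\varepsilon>0$ does a polynomial-time algorithm always find a point of value $O((1+\Phi^*)^{3/2-\varepsilon})$.

In particular, no polynomial-time globalization of the Newton method of [ZPXQ] can improve on this worst-case exponent of the ordinary SVM.

At the cost of a smaller margin, the same construction defeats hypotheses built from any fixed polynomial number of halfspaces.

**Theorem 4.** For all $\varepsilon>0$ and $C\ge1$, it is NP-hard to distinguish the following two cases, for some $\gamma\ge d^{-O(C)}$:

* $\eta_\gamma\le d^{-1+\varepsilon}$;
* every Boolean function of $d^C$ affine halfspaces has error at least $\frac12-d^{-C}$.

All of these follow from a gap between sparse vectors and vectors that are quantitatively far from sparse.

**Theorem 5.** For every $\varepsilon\in(0,1)$, a deterministic polynomial-time algorithm maps $\varphi$ to a rational subspace $V\subseteq\mathbb R^N$, where $N\ge n$ is a power of two, such that:

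* If $\varphi$ is satisfiable, then $V$ contains a nonzero 0/1 vector with at most $N^\varepsilon$ ones.
* Otherwise $\sum_{i\notin T}|x_i|\ge N^{-\varepsilon}\|x\|_1$ for every $x\in V$ and every set $T$ with $|T|\le N^{1-\varepsilon}$.

Over the reals, this strengthens the minimum-distance theorem of [HS]. All our results are worst-case statements, and they do not cover learners whose output is unrestricted.

### 1.3 Method and credit

We work with signed weights on the labels of a constraint system. These are the super-assignments of [DKRS]. We start with one node whose labels are the satisfying assignments of $\varphi$. We then shrink the labels recursively, in the manner of PCP composition [AS, DR].

Each round hashes a matrix along its rows and along its columns, using the lossless expanders of [GUV]. Such hashes preserve the $\ell_1$ norm of sparse signed vectors [BGIKS]. Hair and Sahai also use lossless hashing, to control cancellation, and Section 5 is related to their argument with points, lines and planes.

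Here we must control magnitudes as well as supports, losing only a factor $N^\varepsilon$ over all rounds. We achieve this by repeatedly decoding the residual (Lemma 9) and by changing the field from round to round. We use neither the theorems of [HS] nor the PCP theorem.

## 2. Tables and lossless hashing

**Parameters.** Logarithms are binary. Let $\ell$ be a large integer constant, chosen in Section 6. Put
$$s=1000\lceil\log n\rceil,\qquad k=\ell s,\qquad\Sigma=\mathbb F_2^s.$$
Elements of $\Sigma$ are *symbols*. By padding $\varphi$, we assume that $n$ is large in terms of all constants. Constants in $O(\cdot)$ are absolute unless a subscript indicates otherwise.

A *table* on a finite set $A$ is a vector $\mu\in\mathbb R^A$. We write $\|\mu\|$ for its $\ell_1$ norm and $|\mu|(S)=\sum_{a\in S}|\mu(a)|$. A table is *$K$-sparse* if it has at most $K$ nonzero entries. Tables on subsets are extended by zero.

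For $f:A\to B$, define $(f\mu)(b)=\sum_{f(a)=b}\mu(a)$. This operation increases neither the norm nor the support size. We often use
$$\|f\mu-g\mu\|\le2|\mu|(\{f\ne g\}).\tag{2}$$

The *collision mass* is
$$\operatorname{col}(\mu,f)=\min\{|\mu|(A\setminus T):f\text{ is injective on }T\}.$$
We call a minimizing set $T$ *optimal*.

**Lemma 6.** Let $f:A\to B$ and $g:B\to C$.

(a) $|\operatorname{col}(\mu,f)-\operatorname{col}(\mu',f)|\le\|\mu-\mu'\|$, and $\operatorname{col}(\mu,f)\le\operatorname{col}(\mu,gf)$.

(b) For $S\subseteq B$, we have $|\mu|(f^{-1}S)\le|f\mu|(S)+2\operatorname{col}(\mu,f)$.

(c) $\operatorname{col}(f\mu,g)\le\operatorname{col}(\mu,gf)\le2\operatorname{col}(\mu,f)+\operatorname{col}(f\mu,g)$.

(d) If $F,G:A\to B\times C$ both have first component $f$, then $|\mu|(\{F\ne G\})\le\|F\mu-G\mu\|+2\operatorname{col}(\mu,f)$.

*Proof.* Part (a) is immediate. Let $T$ be optimal for $(\mu,f)$, and let $\mu_T$ be the restriction of $\mu$ to $T$. Then $|\mu_T|(f^{-1}S)=|f\mu_T|(S)$, which gives (b). Also $\|F\mu_T-G\mu_T\|=2|\mu_T|(\{F\ne G\})$, which gives (d).

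If $gf$ is injective on $T'$, then $g$ is injective on $f(T')$, and $|f\mu|(B\setminus f(T'))\le|\mu|(A\setminus T')$. This proves the first inequality in (c).

For the second, let $T''$ be optimal for $(f\mu,g)$. Then $gf$ is injective on $T\cap f^{-1}T''$. The complement of this set has mass $\operatorname{col}(\mu,f)+|f\mu_T|(B\setminus T'')$, which is at most the stated bound. ∎

A family of maps $(h_\sigma)$ is *$\theta$-lossless* if, for a uniformly random seed $\sigma$,
$$\mathbb E_\sigma\operatorname{col}(\mu,h_\sigma)\le\theta\|\mu\|\quad\text{for every $2^k$-sparse }\mu.$$
With $S_x=\{a:|\mu(a)|>x\}$, we have $\operatorname{col}(\mu,f)=\int_0^\infty(|S_x|-|f(S_x)|)\,dx$. So losslessness is equivalent to $\mathbb E_\sigma|h_\sigma(S)|\ge(1-\theta)|S|$ for all $|S|\le2^k$. If $\theta\le1/4$, Lemma 6(b) gives
$$\|\mu\|\le2\,\mathbb E_\sigma\|h_\sigma\mu\|\quad\text{for every $2^k$-sparse }\mu.\tag{3}$$

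**Lemma 7.** If $(h_\sigma)$ is $\theta$-lossless on $A$, then the family
$$(a_1,\dots,a_p,c)\mapsto(h_\sigma a_1,\dots,h_\sigma a_p,c)$$
is $p\theta$-lossless on $A^p\times C$.

*Proof.* Let $\mu_j$ be the $j$th marginal of $|\mu|$, and let $T_j$ be optimal for $(\mu_j,h_\sigma)$. The map is injective on $T_1\times\dots\times T_p\times C$. The complement has mass at most $\sum_j\operatorname{col}(\mu_j,h_\sigma)$. ∎

**Theorem 8** ([GUV, Theorem 3.3]). Let $E\in\mathbb F_q[Y]$ be irreducible of degree $p$. For $\sigma\in\mathbb F_q$ and a polynomial $f$ of degree less than $p$, put
$$h_\sigma(f)=\big((f^{H^i}\bmod E)(\sigma)\big)_{0\le i<u}.$$
Every set $S$ of at most $H^u$ such polynomials satisfies
$$\sum_\sigma|h_\sigma(S)|\ge\big(q-(p-1)(H-1)u\big)|S|.$$

Take $H=2^b$, $q=2^{b'}$ and $u=\lceil k/b\rceil$. We obtain $2^{b'}$ maps
$$\mathbb F_q^p\to\mathbb F_q^{\lceil k/b\rceil}\quad\text{forming a }pk2^{b-b'}\text{-lossless family.}\tag{4}$$
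These maps are $\mathbb F_2$-linear, and they are $\mathbb F_{2^b}$-linear when $b$ divides $b'$. They are computable in time $\mathrm{poly}(p,k,q)$, using [Sh] to find $E$.

## 3. Networks

A *network* is a finite loopless multigraph with two kinds of data. Each node $v$ has a finite, possibly empty, label set $Z_v$. Each edge $e=\{u,v\}$ has maps $f_{e,u}$ and $f_{e,v}$ from $Z_u$ and $Z_v$ to a common set. The network is *satisfiable* if there are labels $z_v\in Z_v$ with $f_{e,u}(z_u)=f_{e,v}(z_v)$ on every edge.

A *state* $\mu$ consists of a table $\mu_v$ on each $Z_v$. It is $K$-sparse if every table is. Put
$$\|\mu\|=\sum_v\|\mu_v\|,\qquad\operatorname{viol}(\mu)=\sum_{e=\{u,v\}}\|f_{e,u}\mu_u-f_{e,v}\mu_v\|.$$
For $R\ge1$, the network is *$(K,R)$-sound* if $\|\mu\|\le R\operatorname{viol}(\mu)$ for every $K$-sparse state.

### 3.1 Refinement

Let $\mathcal N$ have maximum degree at most 3. An *$M$-refinement* $\mathcal N'$ replaces each node $v$ by a *cluster* with at most $M$ nodes and at most $M$ *inner* edges. It replaces each edge by a *bundle* of at most $M$ edges between the two clusters. Thus $\mathcal N'$ has degree at most $4M$.

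Each node $w$ in the cluster of $v$ has an *encoding* $E_w:Z_v\to Z_w$. For a table $\nu$ on $Z_v$, write $E\nu=(E_w\nu)_w$. We require three properties.

* **(R1)** The encodings of any label satisfy all inner edges. If two labels satisfy an edge, their encodings satisfy its bundle.
* **(R2)** Let $K\le2^{k-1}$. Let $y$ be a $K$-sparse state on the cluster of $v$, with total inner violation $\delta$. Then some $K$-sparse table $\nu$ on $Z_v$ satisfies
$$\|y-E\nu\|\le M\delta+2^{-\sqrt k}\|y\|.$$
* **(R3)** For $2^{k-1}$-sparse tables $\nu_u,\nu_v$, the violation of an edge $\{u,v\}$ is at most twice the violation of its bundle by $(E\nu_u,E\nu_v)$.

The relative error $2^{-\sqrt k}$ in (R2) will be far larger than $1/R$. The next lemma removes it by iteration.

**Lemma 9.** If $\mathcal N$ is satisfiable, so is $\mathcal N'$. If $\mathcal N$ is $(K,R)$-sound, $K\le2^{k-1}$ and $14M^2R\le2^k$, then $\mathcal N'$ is $(K2^{-\lceil\sqrt k\rceil},\,32M^3R)$-sound.

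*Proof.* The first claim follows from (R1). Put $j=\lceil\sqrt k\rceil$, and let $y$ be a $K2^{-j}$-sparse state of $\mathcal N'$.

Set $z_0=y$. Given $z_i$ with $i<j$, apply (R2) in every cluster to obtain a state $\nu_i$ of $\mathcal N$, and set $z_{i+1}=z_i-E\nu_i$. Both $z_i$ and $\nu_i$ are $K2^{i-j}$-sparse. By (R1), every $z_i$ has the same inner violation as $y$.

Hence $\nu=\sum_{i<j}\nu_i$ is $K$-sparse, and $z=z_j=y-E\nu$ satisfies
$$\|z\|\le2M\operatorname{viol}(y)+2^{-k}\|y\|.$$
Each node meets at most $3M$ bundle edges. Soundness and (R3) therefore give
$$\|\nu\|\le R\operatorname{viol}(\nu)\le2R\big(\operatorname{viol}(y)+3M\|z\|\big).$$
Consequently
$$\|y\|\le M\|\nu\|+\|z\|\le2MR\operatorname{viol}(y)+7M^2R\|z\|\le16M^3R\operatorname{viol}(y)+\tfrac12\|y\|.\qquad∎$$

### 3.2 A normal form

Large label sets are described implicitly. A *local constraint* is a relation on one, two or three symbols of a label. A *gate* is any function $\Sigma^2\to\Sigma$. Both have truth tables of size $\mathrm{poly}(n)$.

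A network has *complexity $\rho$* if:

* each label set consists of strings of one length, at most $\rho$ symbols, and is defined by local constraints;
* each edge map is given by a circuit with at most $\rho$ gates and at most $\rho$ outputs.

A network is *normal of order $t$* if:

* its degree is at most 3;
* each label set is a subset of $\Sigma^{t\times t}$ defined by local constraints;
* each edge map outputs a list of distinct columns of the label.

**Lemma 10.** A network of complexity $\rho$ and degree at most $\Delta$, where $\Delta\ge1$, can be converted in polynomial time to a normal network of order $3\lceil\sqrt\rho\rceil$. The number of nodes grows by a factor of at most $\Delta$. Satisfiability is preserved, and $(K,R)$-soundness becomes $(K,2\Delta^2R)$-soundness.

*Proof.* Replace $v$ by a path with one node $(v,e)$ for each incident edge $e$. Split the columns into three equal blocks. A label of $(v,e)$ holds a label $z\in Z_v$ in the first block, the gate values of $f_{e,v}$ on $z$ in the second, and $f_{e,v}(z)$ in the third. Unused entries are zero. These conditions are local, and the labels correspond bijectively to $Z_v$.

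Path edges compare first blocks. An edge between $(u,e)$ and $(v,e)$ compares third blocks. Isolated nodes are simply padded. Satisfiability is clearly preserved.

Given a $K$-sparse state $y$ of the new network, let $\mu_v$ be the table at the first node on the path of $v$. Every table on that path is within distance $\delta_v$ of $\mu_v$, where $\delta_v$ is the violation along the path. Thus $\operatorname{viol}(\mu)\le\Delta\operatorname{viol}(y)$ and $\|y\|\le\Delta\|\mu\|+\Delta\operatorname{viol}(y)$. The soundness claim follows. ∎

## 4. Shrinking the labels

**Proposition 11.** Let $\mathcal N$ be normal of order $t\ge2$. Suppose that
$$b=\big\lceil kt^{-1/4}+20\log(tk)+\sqrt k\,\big\rceil\le s.$$
Then one can construct in polynomial time a $2^{O(b)}$-refinement of $\mathcal N$ of complexity $O(\ell^2t^{3/2})$.

*Proof.* Let $\mathbb F=\mathbb F_{2^b}$. Embed $\Sigma$ additively in $\mathbb F^{\lceil s/b\rceil}$, viewed as column vectors. A label then becomes a matrix $a\in\mathbb F^{p\times t}$, where $p=t\lceil s/b\rceil$. Put
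$$r=2\lceil k/b\rceil\le4t^{1/4},\qquad D=4^b.$$
By (4) with $b'=2b$, there are two $pk2^{-b}$-lossless families of matrices
$$\Lambda_\sigma\in\mathbb F^{r\times p},\qquad\Gamma_\tau\in\mathbb F^{r\times t}\qquad(\sigma,\tau\in[D]).$$

Let $J$ range over the sets of at most three columns. There are at most $t^3$ such sets. For a matrix $x$ with $t$ columns, define
$$Q_{\tau,J}(x)=(x\Gamma_\tau^{\mathsf T},x_J).$$
This map commutes with left multiplication by $\Lambda_\sigma$. By Lemmas 6(a) and 7, the families $(\Lambda_\sigma)_\sigma$ and $(Q_{\tau,J})_\tau$ are $\theta$-lossless on all the matrix spaces used below, where
$$\theta=(p+r+3)pk2^{-b}\le6(tk)^32^{-b}\le1/4.$$

**Construction.** Let $Z_{v,J}$ be the set of fillings of the columns $J$ by symbols that satisfy all constraints contained in those columns. A matrix $a$ lies in $Z_v$ exactly when $a_J\in Z_{v,J}$ for every $J$. The cluster of $v$ has:

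* *left nodes* $\sigma$, with label set $\mathbb F^{r\times t}$ and encoding $a\mapsto\Lambda_\sigma a$;
* *right nodes* $(\tau,J)$, with label set $\mathbb F^{p\times r}\times Z_{v,J}$ and encoding $Q_{\tau,J}$.

Join every left node $\sigma$ to every right node $(\tau,J)$. This edge compares $Q_{\tau,J}$ of the left label with $\Lambda_\sigma$ of the right label.

An old edge compares two lists of columns. For each $\sigma$, its bundle compares the same lists of columns at the two left nodes indexed by $\sigma$.

Property (R1) is clear, and (R3) follows from (3).

**Complexity.** A column in $\mathbb F^r$ has $rb\le4k$ bits, so we store it in $4\ell$ symbols. A left label then has $4\ell t$ symbols. A right label needs at most $2tr+3t$ symbols, with $a_J$ stored in its original form so that its constraints stay local. Padding bits are constrained to be zero.

An inner edge map is additive and has at most $4\ell(r+3)$ output symbols. An additive map $\Sigma^i\to\Sigma^j$ needs at most $ij$ gates. Bundle maps only copy symbols. So the complexity is $O(\ell^2r^2t)=O(\ell^2t^{3/2})$.

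**Proof of (R2).** Let $y$ have left tables $\alpha_\sigma$ and right tables $\beta_{\tau,J}$. Each inner edge gives
$$\|Q_{\tau,J}\alpha_\sigma-\Lambda_\sigma\beta_{\tau,J}\|\le\delta.\tag{5}$$
Define
$$e(\sigma,\tau)=\delta+\operatorname{col}(\alpha_\sigma,Q_{\tau,\emptyset})+\sum_J\operatorname{col}(\beta_{\tau,J},\Lambda_\sigma),\qquad\omega=\delta+\frac{\theta\|y\|}D.$$
Losslessness gives $\mathbb E_{\sigma,\tau}\,e(\sigma,\tau)\le\omega$. Fix $\tau_0$ such that $e_\sigma=e(\sigma,\tau_0)$ has mean at most $\omega$. Abbreviate
$$Q=Q_{\tau_0,\emptyset},\quad Q_j=Q_{\tau_0,\{j\}},\quad\beta=\beta_{\tau_0,\emptyset},\quad\beta_j=\beta_{\tau_0,\{j\}}.$$
Let $\pi$ delete the last column, so that $\pi Q_j=Q$ and $\pi\Lambda_\sigma=\Lambda_\sigma\pi$.

*Step 1: recover the columns.* Lemma 6(a), Lemma 6(c) and (5) give
$$\operatorname{col}(\beta_j,\pi)\le\operatorname{col}(\beta_j,\pi\Lambda_\sigma)\le2\operatorname{col}(\beta_j,\Lambda_\sigma)+\delta+\operatorname{col}(\alpha_\sigma,Q)\le2e_\sigma.$$
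Averaging gives $\operatorname{col}(\beta_j,\pi)\le2\omega$. So there is a function $x_j:\mathbb F^{p\times r}\to\mathbb F^p$ whose graph carries all but $2\omega$ of the mass of $\beta_j$. Write $G_j(c)=(c,x_j(c))$.

By (5), $\|\Lambda_\sigma(\pi\beta_j-\beta)\|\le2\delta$ for every $\sigma$. Thus $\|\pi\beta_j-\beta\|\le4\delta$ by (3). Using (2),
$$\|\beta_j-G_j\beta\|\le\|\beta_j-G_j\pi\beta_j\|+4\delta\le8\omega.\tag{6}$$
Let $X(c)$ be the matrix with columns $x_1(c),\dots,x_t(c)$. Put $\nu'=X\beta$. This is a $K$-sparse table on $\mathbb F^{p\times t}$.

*Step 2: compare with the left tables.* Fix $\sigma$. Choose a map $S$ such that $SQ$ is the identity on an optimal set for $(\alpha_\sigma,Q)$. Put
$$Y(c)=S(\Lambda_\sigma c),\qquad F_j(c)=(\Lambda_\sigma c,Y(c)_j).$$
By (2) and the bound $\|Q\alpha_\sigma-\Lambda_\sigma\beta\|\le\delta$,
$$\|\alpha_\sigma-Y\beta\|\le2e_\sigma,\qquad\|Q_j\alpha_\sigma-F_j\beta\|\le2e_\sigma.$$
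By (5) and (6), also $\|Q_j\alpha_\sigma-\Lambda_\sigma G_j\beta\|\le9\omega$.

Both $F_j$ and $\Lambda_\sigma G_j$ have first component $\Lambda_\sigma$. So Lemma 6(d) gives
$$|\beta|\big(\{c:Y(c)_j\ne\Lambda_\sigma x_j(c)\}\big)\le4e_\sigma+9\omega.$$
Summing over $j$ and applying (2), we get $\|Y\beta-\Lambda_\sigma X\beta\|\le2t(4e_\sigma+9\omega)$. Therefore
$$\mathbb E_\sigma\|\alpha_\sigma-\Lambda_\sigma\nu'\|\le28t\omega.\tag{7}$$

*Step 3: compare with the right tables.* For every $\tau$ and $J$, (3), (5) and (7) give
$$\|\beta_{\tau,J}-Q_{\tau,J}\nu'\|\le2\,\mathbb E_\sigma\|\Lambda_\sigma\beta_{\tau,J}-Q_{\tau,J}\Lambda_\sigma\nu'\|\le58t\omega.\tag{8}$$

*Step 4: remove illegal labels.* Let $\nu'_J$ be the restriction of $\nu'$ to $\{a:a_J\notin Z_{v,J}\}$. Then $Q_{\tau,J}\nu'_J$ is the restriction of $Q_{\tau,J}\nu'$ to a set on which $\beta_{\tau,J}$ vanishes. By (8), its norm is at most $58t\omega$. Applying (3) to the family indexed by $\tau$ gives $\|\nu'_J\|\le116t\omega$.

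Let $\nu$ be the restriction of $\nu'$ to $Z_v$. Then $\|\nu-\nu'\|\le116t^4\omega$. Summing over the at most $2Dt^3$ nodes of the cluster,
$$\|y-E\nu\|\le348t^7D\omega=348t^7D\,\delta+348t^7\theta\,\|y\|.$$
The choice of $b$ gives $348t^7\theta\le2^{-\sqrt k}$. All requirements now hold with $M=348t^7D^2=2^{O(b)}$. ∎

## 5. Labels of nearly optimal length

Iterating Proposition 11 gives labels with a constant number of symbols. For the optimal exponent we need labels of only $k+O(s)$ bits. In this section, $P$ is a positive integer bounded in terms of $\ell$.

**Lemma 12.** Let $U=\mathbb F_2^{k+3s}$. One can construct in polynomial time linear maps $\Lambda_1,\dots,\Lambda_D:\Sigma\to U$, with $D^P\le2^{2s}$, that have the following property. For each $p\le P$, the family
$$(u,x_1,\dots,x_p)\mapsto u+\sum_{i=1}^p\Lambda_{\sigma_i}x_i,\qquad\sigma\in[D]^p,$$
is $P2^{-2\sqrt k}$-lossless on $U\times\Sigma^p$.

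*Proof.* Let $W=\mathbb F_2^{k+4s}$. Apply (4) with $b=\lfloor s/P\rfloor$ and $b'=b+\lceil3\sqrt k\rceil$. This gives a $2^{-2\sqrt k}$-lossless family of $D=2^{b'}$ linear maps $h_\sigma$ on $W$. Their outputs have at most $k+b+O_\ell(\sqrt k)$ bits. Hence $D^P\le2^{2s}$ and $\sum_\sigma|h_\sigma W|\le2^{k+3s}$.

For a subspace $U'\subseteq W$, consider the nonnegative integer
$$\Psi(U')=\sum_\sigma\big([h_\sigma W:h_\sigma U']-1\big).$$
Adjoin a uniformly random vector of $W$ to $U'$. An index $I$ is unchanged with probability $1/I$ and is halved otherwise. So $\Psi$ halves in expectation.

Start from $U'=0$ and adjoin a best vector $k+3s$ times, searching $W$ exhaustively each time. This gives $\Psi=0$. After enlarging the subspace if necessary, we have $W=U\oplus\Sigma$ with $h_\sigma U=h_\sigma W$ for every $\sigma$.

Choose linear maps $\Lambda_\sigma:\Sigma\to U$ with $h_\sigma\Lambda_\sigma x=h_\sigma x$. Then $h_\sigma$ factors through $(u,x)\mapsto u+\Lambda_\sigma x$. By Lemma 6(a), the latter family is $2^{-2\sqrt k}$-lossless.

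Now absorb $x_1,\dots,x_p$ one at a time, using independent seeds. By Lemma 7, each step shrinks a set of size at most $2^k$ by an expected fraction of at most $2^{-2\sqrt k}$. ∎

Given a network $\mathcal N$, let $\mathcal N^U$ have label sets $U\times Z_v$ and edge maps $(u,a)\mapsto(u,f_{e,v}(a))$. This preserves satisfiability. It also preserves $(K,R)$-soundness, by applying soundness to each value of $u$ and summing.

**Proposition 13.** Let $\mathcal N$ be normal of order $t$, with $t$ bounded in terms of $\ell$. One can construct in polynomial time a $2^{5s}$-refinement of $\mathcal N^U$ whose label sets have size at most $2^{k+6s}$.

*Proof.* Put $P=t^2$ and view each $Z_v$ as a subset of $\Sigma^P$. For a set $I$ of at most three positions, let $Z_{v,I}\subseteq\Sigma^I$ be defined by the constraints contained in $I$.

**Construction.** The cluster of $v$ has a node $(\sigma,A,I)$ for each $\sigma\in[D]^P$, $A\subseteq[P]$ and $I\subseteq[P]$ with $|I|\le3$. Its label set is $U\times Z_{v,I}$, and its encoding is
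$$E_{\sigma,A,I}(u,a)=\Big(u+\sum_{i\in A}\Lambda_{\sigma_i}a_i,\ a_I\Big).$$

Write $(\sigma,A,I)\to(\sigma',A',I')$ if $I'\subseteq I$, $A\setminus I=A'\setminus I$, and $\sigma$ agrees with $\sigma'$ outside $I$. In that case $E_{\sigma',A',I'}=\phi E_{\sigma,A,I}$ on all of $U\times\Sigma^P$, where
$$\phi(c,x)=\Big(c-\sum_{i\in A\cap I}\Lambda_{\sigma_i}x_i+\sum_{i\in A'\cap I}\Lambda_{\sigma'_i}x_i,\ x_{I'}\Big).$$
For each such pair $w\to w'$ of distinct nodes, add an inner edge comparing $\phi$ of the first label with the second label.

An old edge compares positions $(i_1,\dots,i_p)$ at one end with $p$ positions at the other. For each $\tau\in[D]^p$, take the node $(\sigma,\{i_1,\dots,i_p\},\emptyset)$ with $\sigma_{i_j}=\tau_j$ and all other seeds equal to 1. Join it to the corresponding node of the other cluster, using identity maps. These edges form the bundle.

Property (R1) and the size bounds are clear. Property (R3) follows from Lemma 12 and (3).

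**Proof of (R2).** Let $y=(\mu_w)$. Then
$$\|\phi\mu_w-\mu_{w'}\|\le\delta\quad\text{whenever }w\to w'.\tag{9}$$
Put $\omega=\delta+2^{-2\sqrt k}\|y\|/D^P$, and let $\sigma$ be uniform. Call a nonnegative random quantity *small* if its mean is $O_P(\omega)$. Write $\mu\approx\mu'$ if $\|\mu-\mu'\|$ is small. We omit $A$ from subscripts when $A=[P]$, and then also omit $I$ when it is empty. Let $\pi(c,x)=c$.

*Step 1: the hash value nearly determines the symbols.* Obtain $\sigma'$ from $\sigma$ by resampling the coordinates in $I$. Let $\phi$ belong to $(\sigma',[P],I)\to(\sigma,[P],I)$. By (9) and Lemma 6,
$$\operatorname{col}(\mu_{\sigma,I},\pi)\le\delta+\operatorname{col}(\mu_{\sigma',I},\pi\phi).$$
Given $\sigma'$, the map $\pi\phi$ is a fixed bijection followed by a uniform member of the family in Lemma 12. So $\operatorname{col}(\mu_{\sigma,I},\pi)$ is small.

Choose $x_{\sigma,i}:U\to\Sigma$ whose graph contains an optimal set for $(\mu_{\sigma,\{i\}},\pi)$. For $i\in I$, apply Lemma 6(b) to the map $(c,x)\mapsto(c,x_i)$. With (9) and Lemma 6(a), this gives
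$$|\mu_{\sigma,I}|\big(\{x_i\ne x_{\sigma,i}(c)\}\big)\le\delta+\operatorname{col}(\mu_{\sigma,\{i\}},\pi)+2\operatorname{col}(\mu_{\sigma,I},\pi).\tag{10}$$
The right side is small. Define
$$X_\sigma(c)=\Big(c-\sum_i\Lambda_{\sigma_i}x_{\sigma,i}(c),\ (x_{\sigma,i}(c))_{i\le P}\Big),\qquad\nu_\sigma=X_\sigma\mu_\sigma.$$
Then $E_{\sigma,I}X_\sigma(c)=(c,(x_{\sigma,i}(c))_{i\in I})$. In particular, $E_\sigma\nu_\sigma=\mu_\sigma$. By (2), (10) and (9),
$$\mu_{\sigma,I}\approx E_{\sigma,I}X_\sigma\pi\mu_{\sigma,I}\approx E_{\sigma,I}\nu_\sigma.\tag{11}$$

*Step 2: the decoded tables agree.* Now obtain $\sigma'$ by resampling one coordinate $i$. Fix $j\in[P]$ and put $I=\{i,j\}$. By (9) and (11),
$$E_{\sigma,I}\nu_{\sigma'}=\phi E_{\sigma',I}\nu_{\sigma'}\approx\phi\mu_{\sigma',I}\approx\mu_{\sigma,I}\approx E_{\sigma,I}\nu_\sigma.\tag{12}$$
The map $E_{\sigma,I}$ determines $E_{\sigma'}$, so it is injective on the support of $\nu_{\sigma'}$. The last table in (12) vanishes wherever $x_j\ne x_{\sigma,j}(c)$. Hence
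$$|\nu_{\sigma'}|\big(\{(u,a):a_j\ne x_{\sigma,j}(E_\sigma(u,a))\}\big)$$
is small. Outside the union of these $P$ sets, $X_\sigma E_\sigma$ is the identity. Using (2), and then applying $\pi$ to (12), we get
$$\nu_{\sigma'}\approx X_\sigma E_\sigma\nu_{\sigma'}\approx X_\sigma\mu_\sigma=\nu_\sigma.$$

Resampling the coordinates one after another shows that $\nu_\sigma\approx\nu_{\sigma'}$ for independent $\sigma$ and $\sigma'$. Fix a best value of $\sigma'$. This gives a single $K$-sparse table $\nu'$ on $U\times\Sigma^P$ with $\nu_\sigma\approx\nu'$.

*Step 3: compare with all tables.* Put $z_w=\mu_w-E_w\nu'$. These tables are $2K$-sparse and satisfy (9). We claim that $\|z_{\sigma,A,I}\|$ is small for all $A$ and $I$.

For $A=[P]$ and $I=\emptyset$, this holds because $z_\sigma=E_\sigma(\nu_\sigma-\nu')$. If $\sigma'$ resamples the coordinates in $I$, then Lemma 12, (3) and (9) give
$$\|z_{\sigma,A,I}\|\le2\,\mathbb E_{\sigma'}\|z_{\sigma',A\cup I,\emptyset}\|+2\delta.\tag{13}$$
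For $i\notin A$, (9) gives $\|z_{\sigma,A,\emptyset}\|\le\|z_{\sigma,A,\{i\}}\|+\delta$. Together with (13), this proves the claim for $I=\emptyset$ by downward induction on $|A|$. Then (13) proves it for every $I$.

*Step 4: remove illegal labels.* Let $\nu'_I$ be the restriction of $\nu'$ to $\{a_I\notin Z_{v,I}\}$. Since $\mu_{\sigma,I}$ vanishes on illegal labels, $\|E_{\sigma,I}\nu'_I\|\le\|z_{\sigma,I}\|$. The family $(E_{\sigma,I})_\sigma$ is lossless by Lemmas 12 and 6(a). So $\|\nu'_I\|=O_P(\omega)$ by (3).

Let $\nu$ be the restriction of $\nu'$ to $U\times Z_v$. Summing over the cluster,
$$\|y-E\nu\|=O_P(D^P\omega)\le2^{5s}\delta+2^{-\sqrt k}\|y\|.\qquad∎$$

## 6. Proof of Theorem 5

Start with one node and no edges. Its labels are arrays in $\Sigma^{n\times n}$ that hold a satisfying assignment of $\varphi$ in the first column and zeros elsewhere. This network is normal of order $n$. If $\varphi$ is satisfiable, so is the network. Otherwise its label set is empty, so it is $(2^{k-1},1)$-sound.

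A *round* applies Proposition 11 and then Lemma 10. It changes the order from $t$ to $O(\ell t^{3/4})$. Choose a constant $t_*\ge(8\ell)^4$ such that, for all $t\ge t_*$, the new order is at most $t^{0.9}\le t/16$. Perform rounds while the order is at least $t_*$.

There are $O(\log\log n)$ rounds. Let $t_i$ and $b_i$ be their parameters. Each satisfies $b_i\le s/8+20\log n+o(s)\le s$, as Proposition 11 requires. Moreover,
$$\sum_it_i^{-1/4}\le2t_*^{-1/4},\qquad\sum_i\log t_i\le10\log n.$$
It follows that
$$\sum_ib_i\le\frac s4+200\log n+O(\sqrt k\log\log n)\le s.$$
After the last round, apply Proposition 13.

Round $i$ multiplies both the number of nodes and the soundness constant $R$ by $2^{O(b_i)}$. The final refinement multiplies them by $2^{O(s)}$. So these quantities and all the parameters $M$ remain at most $2^{O(s)}$, with an absolute implied constant. For large $\ell$, the hypothesis $14M^2R\le2^k$ of Lemma 9 therefore holds at each application. The total loss in sparsity is $2^{O(\sqrt k\log\log n)}\le2^{s-1}$.

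For an absolute integer $C_0$, the final network has the following properties.

* It has at most $2^{C_0s}$ nodes and at most $2^{C_0s}$ edges.
* Each label set has size at most $2^{k+6s}$.
* It is satisfiable if $\varphi$ is, and it is $(2^{k-s},2^{C_0s})$-sound otherwise.

It can be written out explicitly in polynomial time.

Let $V$ be its space of states with zero violation, padded with zero coordinates to length $N=2^{k+(C_0+6)s}$. A satisfying labeling gives a 0/1 vector in $V$ with exactly one 1 per node.

Suppose instead that $\varphi$ is unsatisfiable. Let $x\in V$ and $|T|\le2^{k-s}$. Since $x$ has zero violation,
$$\|x_T\|_1\le2^{C_0s}\operatorname{viol}(x_T)=2^{C_0s}\operatorname{viol}(x-x_T)\le2^{2C_0s}\|x-x_T\|_1.$$
Finally, choose $\ell$ so large that $2^{k-s}\ge N^{1-\varepsilon}$ and $1+2^{2C_0s}\le N^\varepsilon$. ∎

## 7. From subspaces to data sets

We hide a weak signal under sparse noise. A sparse weight vector usually misses the noise. A spread weight vector is almost always overwhelmed by it.

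**Lemma 14.** Let $N$ be a power of two, $1\le K\le N$ and $0<f\le1/16$. In time $\mathrm{poly}(N,1/f)$ one can construct a list $\Xi$ of vectors in $\mathbb Z^N$ such that, for uniform $\xi\in\Xi$:

1. $\Pr[\xi_i\ne0]=O(\log(1/f)/K)$ for every $i$.
2. Always $\|\xi\|_1\le(N/K)f^{-O(1)}$.
3. If $x$ has at least $K$ coordinates with $|x_i|\ge1$, then $\Pr[|\langle\xi,x\rangle-c|\le1]\le f$ for every $c\in\mathbb R$.

*Proof.* Call a list *$g$-good* if $\Pr[|\langle\xi,x\rangle|<1]\le g$ for every $x$ as in item 3.

*A first list.* Let $T=\lceil N/K\rceil$ and $\xi=2\sum_{j\le T}\epsilon_je_{i_j}$, where the $e_i$ are the coordinate vectors. The indices $i_j$ are uniform and pairwise independent. The signs $\epsilon_j$ are uniform, four-wise independent, and independent of the indices. Polynomials over $\mathbb F_N$ supply a sample space of size $N^6$. Note that $\Pr[\xi_i\ne0]\le2/K$.

By the second-moment method, some $|x_{i_j}|\ge1$ with probability at least $1/2$. Given such indices, $Y=\sum_j\epsilon_jx_{i_j}$ satisfies $\mathbb EY^2\ge1$ and $\mathbb EY^4\le3(\mathbb EY^2)^2$. The Paley–Zygmund inequality gives $\Pr[|Y|\ge1/2]\ge3/16$. So this list is $29/32$-good.

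*Combining samples.* Given $\xi^1,\dots,\xi^J$, form $\xi=2\sum_jz_j\xi^j$, with the $z_j$ independent and uniform in $[Q]$. If some $|\langle\xi^j,x\rangle|\ge1$, then varying $z_j$ changes $\langle\xi,x\rangle$ in steps of at least 2. In that case $|\langle\xi,x\rangle|<1$ has probability at most $1/Q$. Taking 64 independent samples and $Q=32$ gives a $1/16$-good list.

*Amplification.* This step follows the idea of derandomized squaring [RV]. Put $g_j=2^{-2-2^j}$, so that $g_1=1/16$ and $g_{j+1}=4g_j^2$. Suppose we have a $g_j$-good list whose length is a power of two. Duplicate it if necessary to make its length a square.

On every square number of vertices there is an explicit 8-regular graph whose nontrivial eigenvalues have absolute value at most $5\sqrt2$ [HLW, Section 8]. Put a power of this graph on the list, with degree $g_j^{-O(1)}$ and normalized eigenvalue bound $g_j$. Combine the two ends of a random edge, using $Q=g_j^{-2}$.

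By the expander mixing lemma, both ends fail with probability at most $2g_j^2$. So the new list is $g_{j+1}$-good. Its length is again a power of two.

Stop at the first $j$ with $g_j\le f/2$. Then $g_j>f^2$. Since the $g_j$ decrease doubly exponentially, the length and the norms have grown by a total factor $f^{-O(1)}$. Each vector combines $O(\log(1/f))$ vectors of the first list, and each of those is uniformly distributed in that list.

Finally, multiply by $3z$, where $z$ is uniform in $[\lceil2/f\rceil]$. If $|\langle\xi,x\rangle|\ge1$, at most one value of $z$ puts $3z\langle\xi,x\rangle$ in $[c-1,c+1]$. All three items follow. ∎

### Proof of Theorems 1 and 4

Apply Theorem 5 with a small rational parameter $\varepsilon'$. Apply Lemma 14 with $K=N^{1-\varepsilon'}$ and a value of $f$ chosen below.

Let $\Pi$ be the orthogonal projection onto $V$. It is rational and computable in polynomial time. Choose a rational $\beta\in[\frac12N^{-1-\varepsilon'},N^{-1-\varepsilon'}]$, and put
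$$B=1+\max_{\xi\in\Xi}\|\xi\|_1,\qquad\gamma=\frac\beta{2B},\qquad d=N.$$
For every $\xi\in\Xi$ and $y=\pm1$, include the point
$$a_{\xi,y}=\frac1B\,\Pi(\xi+y\beta\mathbf1)\quad\text{with label }y.$$
These points lie in the unit ball, because $\beta\sqrt N\le1$. Also $\gamma\le1/N$.

*Satisfiable case.* Let $x\in V$ be a 0/1 vector with $L$ ones, where $1\le L\le N^{\varepsilon'}$. Put $w=x/\sqrt L$. If $\xi$ vanishes on the support of $x$, then
$$y\langle w,a_{\xi,y}\rangle=\frac{\beta\sqrt L}B>\gamma.$$
By item 1 of Lemma 14,
$$\eta_\gamma=O\big(N^{-1+2\varepsilon'}\log(1/f)\big).\tag{14}$$

*Unsatisfiable case.* Consider an open or closed halfspace with boundary $\langle w,a\rangle=c_0$. Put $x=\Pi w/B$, so that
$$\langle w,a_{\xi,y}\rangle=\langle x,\xi\rangle+y\beta\langle x,\mathbf1\rangle.$$
If $x=0$, the halfspace separates no pair $a_{\xi,1},a_{\xi,-1}$. Otherwise, rescale $(w,c_0)$ so that $\beta\|x\|_1=1$.

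The set $T=\{i:|x_i|\ge1\}$ has more than $K$ elements. If it did not, Theorem 5 would give
$$N>\sum_{i\notin T}|x_i|\ge N^{-\varepsilon'}/\beta\ge N.$$
Since $|\beta\langle x,\mathbf1\rangle|\le1$, a pair can be separated only if $|\langle x,\xi\rangle-c_0|\le1$. By item 3 of Lemma 14, this happens for at most an $f$ fraction of the pairs.

A function of $J$ halfspaces therefore gives both points the same label in at least a $1-Jf$ fraction of the pairs. Its error is at least
$$\tfrac12(1-Jf).\tag{15}$$

*Parameters for Theorem 1.* Take $f=N^{-\varepsilon'}$. Then $B\le N^{O(\varepsilon')}$, so $\gamma\ge N^{-1-O(\varepsilon')}$. By (14), $\eta_\gamma\le N^{-1+3\varepsilon'}$ in the satisfiable case. For $\varepsilon'$ small enough, this is at most $\gamma^{1-\varepsilon}$, and also $\gamma\ge N^{-2}$. Hence $f\le\gamma^{\varepsilon'/2}$, and (15) gives the theorem with $c=\varepsilon'/4$.

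*Parameters for Theorem 4.* Take $\varepsilon'\le\varepsilon/3$ and $f=N^{-2C}$. Then $\gamma\ge N^{-O(C)}$, and (14) and (15) give the two cases. ∎

### Proof of Corollary 2

Apply Theorem 1 with $\varepsilon/2$. Run the learner on the uniform distribution over the data set, with $\delta=1/8$.

If $\varphi$ is satisfiable, a successful run returns a halfspace of error at most $\gamma^{\varepsilon/2}+1/8<1/3$. If $\varphi$ is unsatisfiable, no such halfspace exists. We can compute the error of the output, so 3-SAT is in RP. ∎

### Proof of Corollary 3

Let $H$ be the objective (1) with the count replaced by $\sum_i(1-y_i(\langle w,a_i\rangle+w_0))_+$. A point counted in $\Phi(2w,2w_0)$ has hinge loss greater than $1/2$ at $(w,w_0)$. Thus
$$\Phi(2w,2w_0)\le4H(w,w_0).$$

Clipping $w_0$ to the range $|w_0|\le1+\|w\|_2$ does not increase $\Phi$. Since $\Phi$ is lower semicontinuous, it has a minimizer in this range, and that minimizer has $\|w\|_2\le\sqrt{\Phi^*}$. There, each counted point has hinge loss at most $2+2\sqrt{\Phi^*}$, and every other point has hinge loss zero. So
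$$\min H\le(2+2\sqrt{\Phi^*})\Phi^*\le4(1+\Phi^*)^{3/2}.$$
This proves the upper bound.

For the lower bound we may assume $\varepsilon<1$. Take the data set of Theorem 1, and choose a rational $\lambda$ with
$$\gamma^{-3+\varepsilon}\le\lambda m\le2\gamma^{-3+\varepsilon}.$$
If $\varphi$ is satisfiable and $w$ attains $\eta_\gamma$, then $\Phi^*\le\Phi(w/\gamma,0)\le3\gamma^{-2}$. The assumed algorithm then returns a point of value $O(\gamma^{-3+2\varepsilon})$.

If $\varphi$ is unsatisfiable, every point has value at least $\lambda m/3\ge\gamma^{-3+\varepsilon}/3$. For large $n$, the returned value distinguishes the two cases. ∎
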